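\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notations}{Notations}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\mm}{\mathsf m}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\SC}{SC}

\begin{document}

\begin{abstract}
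Haase and Zharkov constructed K\"ahler metrics on Calabi-Yau toric hypersurfaces $Z_s$ which collapse to a sphere with a bi-polyhedral affine structure. When this structure is Monge-Amp\`ere we prove their theorem for the Ricci-flat metrics, in every dimension, and find the exponent of the collapse: the Gromov-Hausdorff distance to the sphere is $(\log|s|)^{-1+o(1)}$.
\end{abstract}

\title[The rate of collapse of toric hypersurfaces]{Integral affine structures on spheres and the rate of collapse of Calabi-Yau toric hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In this paper we measure how fast the Ricci-flat metrics on Calabi-Yau toric hypersurfaces $Z_s$, of dimension $n\ge2$, collapse at the large complex structure limit. Haase and Zharkov \cite{HZ1,HZ2} attached to such a family a sphere $\Sigma$ with a discriminant $D$, and torus bundles $W_s$ over $\Sigma\setminus D$. For each bi-polyhedral K\"ahler affine structure on $\Sigma\setminus D$ they built K\"ahler metrics on $Z_s$ which converge to $\Sigma$ and agree with those of $W_s$ away from $D$. These metrics are not Ricci-flat, and all the errors are $o(1)$.

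Our main result is Theorem~\ref{thm:main}. Suppose that the bi-polyhedral structure solves the real Monge-Amp\`ere equation in a weak sense; we then call the data {\it admissible}. Put $L=\log|s|$ and give $Z_s$ its {\it Ricci-flat} metric, scaled by $L^{-1}$. Then for all small $\delta,\kappa>0$:
\begin{itemize}
\item The Gromov-Hausdorff distance satisfies
$$cL^{-1}\le d_{GH}(Z_s,\Sigma)\le CL^{-1+\delta}.$$
For $n=2$ it is at least $cL^{-1}\sqrt{\log L}$, so the upper bound is false with $\delta=0$.
\item The part of $Z_s$ at distance $r\ge L^{-1+\kappa}$ from the discriminant embeds in $W_s$. There the complex structures agree up to $O(e^{-cL^\kappa})$, and the metrics up to $O(L^{\delta}(Lr)^{-2})$.
\item The rest of $Z_s$ carries a fraction $O(L^{-2+2\kappa+\delta})$ of the volume.
\end{itemize}
The hypothesis is mirror symmetric, so the dual family collapses to the same sphere with the same exponent. It is also an open condition. It holds for the Fermat families in $\mathbb P^{n+1}$, and on a non-empty open subset of every secondary cone for hypersurfaces of degree $n+2$ and for their mirrors (Proposition~\ref{prop:exist}).

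The collapse was conjectured in \cite{KS,GW}. For elliptic K3 surfaces Gross and Wilson \cite{GW} described the metric by gluing, and the square root of a logarithm appears there in the diameter of the singular fibers; see also \cite{OO}. In higher dimensions Y.~Li \cite{Li1} proved subsequential Gromov-Hausdorff convergence for the Fermat family. The limiting equation was solved, as a transport problem, in \cite{HJMM,AH}, and H\"older regularity for the simplex is proved in \cite{AHJMM}. Convergence on a region of almost full volume is now known for all polarized maximal degenerations \cite{Li2,Li3,BL}. We know of no rate in the literature for $n\ge3$.

Several tools are adapted from other work. The monotonicity formula of Section~\ref{sec:mono} is a version, for boundaries of polytopes, of the one Collins and Tong \cite{CT} found for convex domains. The use of Savin's theorem follows \cite{Li1}. Smoothing the distance by the heat flow, to control its Hessian along geodesics, is an idea of Colding and Naber \cite{CN}. Lemma~\ref{lem:transfer} comes from viewing the graph of a transport map as a spacelike submanifold \cite{KMW}.

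One would like to have the exact rate for every maximal degeneration, and we fall short of this in two ways. We do not determine the factor $L^{o(1)}$. And not all data are admissible \cite{AH}; about the others we prove nothing.

\begin{notations}
We follow \cite{HZ2}, with the signs of $\lambda$ and $\nu$ reversed.
\begin{itemize}
\item $\Delta\subset M_\R$ and $\Delta^\vee\subset N_\R$ are dual reflexive polytopes of dimension $n+1$, and $S,T$ are coherent triangulations of their boundaries. The letters $v,w$ denote vertices of $S,T$. Thus $\la v,w\ra$ is an integer $\le1$.
\item $\SC(S)$ is the open cone of real vectors $\lambda=(\lambda_v)$ which extend to strictly convex piecewise linear functions on the fan over $S$. Similarly $\nu\in\SC(T)$.
\item $\ell_v(x)=\lambda_v-\la v,x\ra$ and $\ell_w(p)=\nu_w-\la p,w\ra$. The simple polytopes $P=\{\ell_v\ge0\}\subset N_\R$ and $Q=\{\ell_w\ge0\}\subset M_\R$ have facets $P_v$ and $Q_w$.
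\item $X_T\supset\T=N\otimes\C^*$ is the toric orbifold of $Q$. Its divisor $D_w$ is approached when $\log|z|\to\infty$ in the direction $w$.
\item $c,C$ are positive constants which may change from line to line.
\end{itemize}
\end{notations}

\section{The model: Monge-Amp\`ere structures on the sphere}
\subsection{Admissible pairs}
Give $\partial P$ and $\partial Q$ their lattice Lebesgue measures, and let $c_0=\Vol\partial Q/\Vol\partial P$. Let $\gamma$ be a coupling of $c_0\,dx$ and $dp$ which maximizes $\int\la p,x\ra d\gamma$. By Kantorovich duality \cite[Theorem 5.10]{Vil} there are convex functions
$$\Phi(x)=\max_{p\in\partial Q}\{\la p,x\ra-\hat\Phi(p)\},\qquad \hat\Phi(p)=\max_{x\in\partial P}\{\la p,x\ra-\Phi(x)\}$$
on $N_\R$ and $M_\R$ such that $\gamma$ is supported on
$$\Sigma:=\{\xi=(x,p)\in\partial P\times\partial Q: E(x,p)=0\},\qquad E(x,p):=\Phi(x)+\hat\Phi(p)-\la p,x\ra .$$
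Any optimal coupling determines the gradient of $\Phi$ almost everywhere on each facet. So $E$ is unique, and by the Arzel\`a-Ascoli theorem it depends continuously on the polytopes.

\begin{defn}
The pair $(\lambda,\nu)$ is {\it admissible} if $\Sigma$ is the graph of a bijection $\partial P\to\partial Q$, and $\la v,w\ra=1$ whenever $\Sigma$ meets $P_v\times Q_w$.
\end{defn}

This is what the affine Calabi conjecture of \cite{HZ2} predicts for $(\lambda,\nu)$, with no smoothness required. We fix an admissible pair $(\lambda_0,\nu_0)$ and let $(\lambda,\nu)$ range over a small neighborhood of it. All constants will be uniform on this neighborhood. By compactness there is $H_0>0$ such that for $x\in P_v$, $p\in Q_w$, $x_0\in\partial P$ and $p_0\in\partial Q$,
\begin{equation}\label{eq:pair}
E(x,p_0),\ E(x_0,p_0),\ E(x_0,p)\le4H_0\quad\Longrightarrow\quad\la v,w\ra=1 .
\end{equation}

\subsection{The shape of sections}
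The {\it $w$-top} of $P$ is the union of the facets with $\la v,w\ra>0$, that is, with $\la v,w\ra=1$. It projects bijectively onto the image of $P$ in $N_\R/w$, preserving measure. The $v$-top of $Q$ is defined in the same way.

Let $x_0\in P_{v_0}$ and $p_0\in Q_{w_0}$ satisfy $E(x_0,p_0)\le H\le H_0$. For $x\in\partial P$ and $p\in\partial Q$ write
$$x-x_0=y-hw_0,\quad p-p_0=\eta-kv_0,\qquad y\in v_0^\perp,\ \eta\in w_0^\perp .$$
Then $h=\ell_{v_0}(x)\ge0$ and $k=\ell_{w_0}(p)\ge0$, and
\begin{equation}\label{eq:E}
E(x,p)=E(x,p_0)+E(x_0,p)-E(x_0,p_0)-\la\eta,y\ra-hk .
\end{equation}
The convex function $E(\cdot,p_0)$ does not increase in the direction $w_0$. Hence its restriction to the $w_0$-top is a convex function $u(y)$. Likewise $E(x_0,\cdot)$ gives a convex function $\hat u(\eta)$. Put $A_t=\{u\le t\}$ and $B_t=\{\hat u\le t\}$. For $t\le4H_0$, by \eqref{eq:pair}, $A_t$ lies in the interior of the domain of $u$ and accounts for all $x\in\partial P$ with $E(x,p_0)\le t$. The same holds for $B_t$. We call a convex body $K$ {\it balanced} if $-cK\subset K$.

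\begin{lemma}\label{lem:sections}
The bodies $A=A_{2H}$ and $B=B_{2H}$ are balanced, with volumes between $cH^{n/2}$ and $CH^{n/2}$. On $A\times B$ we have $hk\le CH$.
\end{lemma}
\begin{proof}
If $(x,p)\in\Sigma$ and $x\in\inte P_v$, then $p-p_0$ mod $v$ is a slope of $u$, and $p$ lies on the $v$-top. So $\det\partial^2u\ge c_0$ in the sense of Alexandrov. Comparison with a quadratic function on the John ellipsoid gives $|A|\le CH^{n/2}$. Similarly $|B|\le CH^{n/2}$.

Let $\Pi\subset v_0^\perp$ be spanned by the $w-w_0$ with $Q_w$ meeting $B$, and let $\Pi^\perp\subset w_0^\perp$ be its annihilator. By \eqref{eq:pair}, every $v$ with $P_v$ meeting $A$ vanishes on $\Pi$. A point of $A\cap\Pi$ on $P_v$ therefore has $0=\ell_v(x_0)+h$, so $h=0$. In the same way $k=0$ on $B\cap\Pi^\perp$.

For $y\in A\cap\Pi$ we have $x\in P_{v_0}$, and the minimum $0$ of $E(x,\cdot)$ is attained on the $v_0$-top. By \eqref{eq:E},
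$$u(y)=E(x_0,p_0)+\max_\eta\{\la\eta,y\ra-\hat u(\eta)\}.$$
If $\la\eta,y\ra\le H/2$ on $B$, the concave function in braces is smaller on $\partial B$ than at $0$. Then $u(y)\le3H/2$, so $y\notin\partial A$. This and the dual argument give
$$A\cap\Pi\supset\tfrac H2(B/\Pi^\perp)^\circ,\qquad B\cap\Pi^\perp\supset\tfrac H2(A/\Pi)^\circ,$$
where $\circ$ denotes the polar body. The inequality $|A|\ge c|A\cap\Pi|\,|A/\Pi|$ of \cite{RS} now yields
$$CH^n\ge|A||B|\ge cH^n\,|A/\Pi|\,|(A/\Pi)^\circ|\cdot|B/\Pi^\perp|\,|(B/\Pi^\perp)^\circ| .$$
A body $K$ in John position has $|K||K^\circ|\ge c/\dist(0,\partial K)$. So $A/\Pi$ and $B/\Pi^\perp$ are balanced, and all the volume inequalities above are equalities up to constants. In particular $A\cap\Pi$ contains a balanced body of comparable volume, so it is balanced.

Given $y\in A$, choose $y'\in A$ congruent to $-cy$ mod $\Pi$. Then $y'+cy\in C(A\cap\Pi)$, so $-cy=y'-(y'+cy)\in CA$. Thus $A$ is balanced, and so is $B$. Finally \eqref{eq:E} gives $\la\eta,y\ra+hk\le4H$ on $A\times B$. Since $A$ is balanced it follows that $\la\eta,y\ra\ge-CH$, and $hk\le CH$.
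\end{proof}

The lemma says that $A_{2H}$ is balanced about every point of $A_H$. Taking the origin $(x_0,p_0)$ in $\Sigma$ we get
\begin{equation}\label{eq:growth}
(1+c)A_H\subset A_{2H},\qquad(1+c)B_H\subset B_{2H}\qquad(H\le H_0).
\end{equation}

\begin{prop}\label{prop:exist}
The admissible pairs form an open subset of $\SC(S)\times\SC(T)$. If $\Delta$ or $\Delta^\vee$ is the Newton simplex of the hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$, this subset is non-empty for all $S,T$. It is everything when $S,T$ consist of the faces of the two simplices.
\end{prop}
\begin{proof}
By \eqref{eq:growth}, condition \eqref{eq:pair} forces $A_0$ and $B_0$ to be points. So it implies admissibility, which proves the first claim.

In the last case $P$ and $Q$ are homothetic to the two simplices, and $\la v_j,w_i\ra=1$ for $i\ne j$. By \cite[Theorem B and Step 1 of its proof]{AHJMM}, $\Sigma$ is the graph of a homeomorphism, and the facets through $x$ and through $p$ have disjoint index sets. This is admissibility.

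For finer triangulations, add to such a pair a small multiple of an element of $\SC(S)\times\SC(T)$. The polytopes change little. A new facet $P_v$ is close to all the old facets whose normals span the face containing $v$, and the same holds for $Q_w$. So \eqref{eq:pair} persists.
\end{proof}

Set $U_v=\{x\in\inte P_v\}$ and $V_w=\{p\in\inte Q_w\}$, and let $D\subset\Sigma$ be the complement of all these sets. The gradient $p$ mod $v$ of $\Phi|_{\inte P_v}$ is continuous and injective. Hence this function is a strictly convex Alexandrov solution of $\det\partial^2\Phi=c_0$, and it is smooth \cite{Fig}. The same applies to $\hat\Phi|_{\inte Q_w}$. As in \cite{HZ2} we obtain dual affine coordinates
$$(y,\eta)=(x,\ p\bmod v)\ \text{ on }U_v,\qquad(y,\eta)=(x\bmod w,\ p)\ \text{ on }V_w,$$
and a Hessian metric $g_\Sigma=\la d\eta,dy\ra$ on $\Sigma\setminus D$. Its matrix $G=\partial\eta/\partial y$ has determinant $c_0$. For $p_1\in Q_w$ we write $u_w(y)$ for $\Phi(x)-\la p_1,x\ra$, where $x=x(y)$ is the point of the $w$-top above $y\in N_\R/w$. This is a potential for $g_\Sigma$ on $V_w$, and on each $U_v$ with $\la v,w\ra=1$.

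\subsection{A monotonicity formula}\label{sec:mono}
We use a Euclidean norm on $N_\R\times M_\R$.

\begin{prop}\label{prop:lip}
For every $\delta>0$ and all $\xi,\xi'\in\Sigma$,
$$c_\delta|\xi-\xi'|^{2+\delta}\le E(x,p')\le\la p-p',x-x'\ra .$$
In particular $|\xi-\xi'|^{1+\delta}\le C_\delta\min(|x-x'|,|p-p'|)$.
\end{prop}
\begin{proof}
The right side equals $E(x,p')+E(x',p)$, which gives the upper bound. For the lower bound it suffices, by symmetry, to prove $\diam A_H\le C_\delta H^{1/2-\delta}$ for every origin $\xi_0\in\Sigma$. Consider the functions
$$f=\la p-p_0,x-x_0\ra=E(x,p_0)+E(x_0,p),\qquad\zeta=E(x,p_0)-E(x_0,p)$$
on $\Sigma$.

{\it Step 1.} On $U_v\cap V_w$ put $a=\ell_v(x_0)$, $b=\ell_w(p_0)$ and
$$X=x-x_0-aw\in v^\perp,\qquad Y=p-p_0-bv\in w^\perp .$$
Then $f=\la Y,X\ra+ab$, $df=Y+GX$ and $d\zeta=Y-GX$. Let $\partial_X$ and $\partial_Y$ be the derivatives obtained by moving $x$ along $X$ and $p$ along $Y$. We find
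\begin{equation}\label{eq:XY}
\partial_Xf+\partial_Yf=2\la Y,X\ra+\la GX,X\ra+\la Y,G^{-1}Y\ra=4(f-ab)+|d\zeta|^2_{g_\Sigma}.
\end{equation}
Lemma~\ref{lem:sections}, with origin $\xi$ and $H=f(\xi)$, shows that $ab\le Cf$ where $f\le H_0$.

For $0<t<1$ and $\xi\in V_w$ let $x_t=x_0+t(x-x_0)+\sigma w$, with $\sigma\ge0$ chosen so that $x_t$ is on the $w$-top. Then $\sigma\le C(1-t)$. The map $x\mapsto x_t$ is a homothety mod $w$, so it multiplies measure by $t^n$. It is injective on $\bigcup V_w$, because $x_t=x'_t$ gives
$$t\la p-p',x-x'\ra=\sigma'\la p-p',w'\ra-\sigma\la p-p',w\ra\le0 .$$
Let $\xi_t=(x_t,p_t)\in\Sigma$. From $\la p_t-p,x_t-x\ra\ge0$ and $\la p_t-p,w\ra\le0$ we get $\la p_t-p,x-x_0\ra\le0$. Hence $f(\xi_t)\le f(\xi)+C(1-t)$.

Let $\chi(t)=(1-t)_+^2$. By injectivity, $\int\chi(f/H)\,d\gamma\ge t^n\int\chi(f(\xi_t)/H)\,d\gamma$. Almost everywhere $x_t=x-(1-t)X$ for $t$ near $1$. The one-sided bound on $f(\xi_t)$ allows us to use Fatou's lemma as $t\to1$:
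$$n\int\chi(f/H)\,d\gamma\ge H^{-1}\int|\chi'(f/H)|\,\partial_Xf\,d\gamma .$$
Add the dual inequality and use \eqref{eq:XY}. For $J(H)=H^{-n/2}\int\chi(f/H)\,d\gamma$ the result is
$$-4HJ'(H)\ge H^{-1-n/2}\int|\chi'(f/H)|\,\bigl(|d\zeta|^2-4ab\bigr)\,d\gamma .$$
We have $0\le J\le C$, since $\{f\le H\}\subset A_H$. The term with $ab$ is bounded by the sum of $Cab/H$ over the pairs $(v,w)$ with $ab\le CH$, and this has bounded integral against $dH/H$. So with $H_j=2^{-j-2}H_0$,
\begin{equation}\label{eq:sum}
\sum_{j\ge0}H_j^{-1-n/2}\int_{\{f\le H_j\}}|d\zeta|^2\,d\gamma\le C .
\end{equation}

{\it Step 2.} Return to the coordinate $y$ of Lemma~\ref{lem:sections}. On $P_v$ we have
$$y\cdot\nabla u=\la p-p_0,x-x_0-aw_0\ra=f+ak,\qquad\text{so}\qquad2u-y\cdot\nabla u=\zeta-ak .$$
In particular $f\le u(2y)$, and $\frac12A_H\subset\{f\le H\}$.

Suppose that $a=\ell_v(x_0)>0$, and let $i$ be the last index such that $P_v$ meets $A_{H_i}$. At a common point $\la v,y\ra\ge a$, while $h\ge\la v,y\ra-a$ everywhere. By \eqref{eq:growth}, for $j\le i$ the function $h$ exceeds $c(1+c)^{i-j}a$ somewhere on $A_{2H_j}$. Lemma~\ref{lem:sections} then gives $ak\le C(1+c)^{j-i}H_j$ on $B_{H_j}$. Together with \eqref{eq:sum} this provides numbers $\delta_j$, with $\sum\delta_j\le C$, such that
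$$\int_{\frac12A_{H_j}}|d\zeta|^2\le\delta_jH_j^{1+n/2},\qquad|2u-y\cdot\nabla u-\zeta|\le\delta_jH_j\ \text{ on }\tfrac12A_{H_j}.$$

{\it Step 3.} Divide $u$ and $\zeta$ by $H_j$. Make a linear change of $y$ so that $A=A_{H_j}$ lies between two fixed balls about $0$. By convexity $\int_{A/2}\operatorname{tr}G\le C$, so the Cauchy-Schwarz inequality gives $\int_{A/2}|\nabla\zeta|\le C\sqrt{\delta_j}$. Here $\zeta\in W^{1,1}$, since it is continuous, and locally Lipschitz off finitely many hyperplanes.

By the Poincar\'e inequality, any limit of such normalized functions $u$ with $\delta_j\to0$ has $2u-y\cdot\nabla u$ constant on $A/2$. Letting $y\to0$ shows that the constant is $0$. So the limit is homogeneous of degree $2$. By \eqref{eq:growth}, $u\ge c_1$ on $\partial(A/2)$ for a fixed $c_1>0$. Hence for each $\theta\in(0,1)$,
$$A_{c_1\theta^2H_j/2}\subset\theta A_{H_j}$$
as soon as $\delta_j$ is small in terms of $\theta$. This excludes a bounded number of $j$. Choose $\theta$ with $c_1\theta^2/2=2^{-l}$, $l\in\mathbb N$. Then $\diam A_{H_{il}}\le C_\theta\theta^i$ for all $i$. The resulting exponent tends to $1/2$ as $\theta\to0$.
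\end{proof}

\subsection{Geometry near the discriminant}
Let $r_P$ be the gap between the two smallest of the $\ell_v(x)$, and define $r_Q$ in the same way. Set
$$r=\max(r_P,r_Q),\qquad\Sigma(\rho)=\{r\ge\rho\}.$$
Then $D=\{r=0\}$. We fix a small ball $K_0$ in some $U_v\cap V_w$.

From now on $\e$ is a small parameter. We write $a\lesssim b$ if $a\le C_\delta\e^{-\delta}b$ for every $\delta>0$, and $a\approx b$ if $a\lesssim b\lesssim a$. A quantity is $O(\e^\infty)$ if it is $O(\e^k)$ for every $k$.

\begin{lemma}\label{lem:geom}
Let $\e\le\rho\le R\le C$, with $\rho$ small.
\begin{enumerate}
\item On $\Sigma(\rho)$ the eigenvalues of $G$ are $\approx1$, and $|\partial^kG|\lesssim r^{-k}$.
\item A Euclidean ball of radius $R$ in $\Sigma$ has measure $\approx R^n$. Its part outside $\Sigma(\rho)$ is covered by $\lesssim(R/\rho)^{n-2}$ balls of radius $\rho$, and lies at distance $\lesssim\rho$ from $D$.
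\item Every point is at distance $\lesssim\rho$ from $\Sigma(\rho)$. Any $\xi,\xi'\in\Sigma(\rho)$ are joined in $\Sigma(\rho)$ by a path of $g_\Sigma$-length $\lesssim|\xi-\xi'|+\rho$.
\item Every Lipschitz function $f$ on $\Sigma(\rho)$ satisfies
$$R^{-2}\int_{\Sigma(\rho)\setminus\Sigma(R)}f^2\lesssim\int_{\Sigma(\rho)}|df|^2+\int_{K_0}f^2 .$$
\end{enumerate}
\end{lemma}
\begin{proof}
One of the affine charts contains a ball of radius $\gtrsim r$ about $\xi$. There the potential minus its tangent function is $E(\cdot,p)$. By Proposition~\ref{prop:lip} this ball contains a section of height $\approx r^2$ with all axes $\approx r$. The interior estimates of Pogorelov and Calabi \cite{Fig} on the normalized section give (1).

For the rest we introduce {\it mixed coordinates}. Let $\xi_0$ be a point of the sphere of $(\lambda_0,\nu_0)$, and let $v_0,v_1,\dots$ and $w_0,w_1,\dots$ index the facets through it. Let $\Pi$ be the span of the $w_i-w_0$. With $y,\eta$ as in \eqref{eq:E} put
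$$\mm=(y\bmod\Pi,\ \eta\bmod\Pi^\perp)\in\R^n .$$
The differences $\ell_{v_i}-\ell_{v_0}$ are independent affine functions of the first component, and the $\ell_{w_i}-\ell_{w_0}$ of the second. For $\xi,\xi'\in\Sigma$ near $\xi_0$,
$$\la p-p',x-x'\ra=\la\eta-\eta',y-y'\ra+(h-h')(k-k')\le C|\mm-\mm'|\,|\xi-\xi'| .$$
Hence $|\xi-\xi'|^{1+\delta}\le C_\delta|\mm-\mm'|$. With (1) the same inequality gives $g_\Sigma\approx|d\mm|^2$ on $\Sigma(\rho)$. By invariance of domain the image of $\mm$ contains a cube of fixed size. Finitely many such cubes cover $\Sigma$, for all nearby $(\lambda,\nu)$.

In a cube, $\Sigma(\rho)$ is the union of the convex sets
\begin{equation}\label{eq:pieces}
\{\ell_{v'}-\ell_v\ge\rho\text{ for all }v'\ne v\},\qquad\{\ell_{w'}-\ell_w\ge\rho\text{ for all }w'\ne w\}.
\end{equation}
The first kind constrains only the first component of $\mm$, and the second kind only the second. The complement lies within $C\rho$ of $D$, which is polyhedral of codimension $2$. This proves (2). For (3), move each point by $C\rho$ into the intersection of two sets of different kinds, and then change the two components of $\mm$ one after the other.

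The sets \eqref{eq:pieces} overlap in balls of fixed size, in a connected pattern. So the Poincar\'e inequality on convex sets bounds the $H^1$-norm of $f$ on each of them as required in (4). Extend $f$ from such a set to $H^1(\R^n)$. The embedding $H^1(\R^2)\subset L^q$, $q<\infty$, shows that the integral of $f^2$ over the $CR$-neighborhood of a plane of codimension $2$ is $\lesssim R^2\|f\|_{H^1}^2$. This proves (4).
\end{proof}

Let $d_\Sigma$ be the length metric of $g_\Sigma$. Taking $\e=\rho$ in (3) and summing over dyadic $\rho$ gives
\begin{equation}\label{eq:holder}
d_\Sigma(\xi,\xi')\le C_\delta|\xi-\xi'|^{1-\delta}.
\end{equation}
So $d_\Sigma$ extends continuously to $\Sigma$.

\section{Potentials and metrics on the hypersurfaces}
Let $L$ be large and put $\Log z=L^{-1}\log|z|$. Let $Z\subset X_T$ be the closure of
$$\Bigl\{z\in\T:\sum_{m\in\Delta\cap M,\ m\ne0}c_mz^m=1\Bigr\}.$$
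We assume that $|c_v|=e^{-L\lambda_v}$, and that the other monomials are at most $e^{-cL}$ on $\Log^{-1}(P)$. Then $Z$ is nondegenerate, hence a Calabi-Yau orbifold \cite{Bat,HZ1}. Let $\omega$ be its Ricci-flat form in the class $\frac{2\pi}L\sum\nu_w[D_w]$ (see \cite{Yau,Joy}), with metric $g$ and distance $d$.

We write $\omega=dd^c\varphi$ on $Z\cap\T$, where $dd^c=2\sqrt{-1}\partial\bar\partial$. The function $\varphi-\la p,\Log\ra$ extends smoothly to a point of $Z$ if $\la p,w\ra=\nu_w$ for all $D_w$ through that point. The toric potential $\psi=\Phi\circ\Log$ defines a positive current in the same class, and $\varphi-\psi$ is continuous on $Z$.

Unless stated otherwise $\e$ is {\it any} small number with $\e\ge1/L$. We fix $\kappa\in(0,1)$ and put $\rho=\e^{1-\kappa}$. Constants may depend on $\kappa$.

\subsection{The projection to the sphere}
For $x\in N_\R$ choose $p\in\partial Q$ with $E(x,p)=0$, and let $\pi(x)=(x^\circ,p)\in\Sigma$. For any $\xi'\in\Sigma$ we have $E(x',p)+E(x,p')=\la p-p',x-x'\ra$. So Proposition~\ref{prop:lip} gives
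\begin{equation}\label{eq:pi}
|\pi(x)-\xi'|^{1+\delta}\le C_\delta|x-x'|,\qquad E(x,p')\le C_\delta|x-x'|^{2-\delta}.
\end{equation}
If $x\notin P$, the maximum of $\la\cdot,x\ra-\hat\Phi$ over $Q$ is attained on $\partial Q$, because all slopes of $\hat\Phi$ lie in $P$. The only slope of $\hat\Phi$ at $p$ is $x^\circ$. Hence
\begin{equation}\label{eq:cone}
x=x^\circ+\sum_{w:\,p\in Q_w}\sigma_ww,\quad\sigma_w\ge0,\qquad E(x,p')=E(x^\circ,p')+\sum\sigma_w\ell_w(p').
\end{equation}
Thus $p$ and the $\sigma_w$ are unique and continuous in $x$, and $\sum\sigma_w\le C\dist(x,P)$.

For $z\in Z\cap\T$ put $\pi(z)=\pi(\Log z)$. At the other points of $Z$ let $\pi(z)$ be any limit of such values. If $x=\Log z$ lies in $P$, it is within $C/L$ of $\partial P$, since some monomial has modulus at least $c$. Then $|x-x^\circ|\le C_\delta L^{-1+\delta}$ and $E(x,p')=E(x^\circ,p')-\la p'-p,x-x^\circ\ra$. With \eqref{eq:cone} we get, for all $z\in Z\cap\T$ and $\xi'\in\Sigma$,
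\begin{equation}\label{eq:coerc}
|\pi(z)-\xi'|^{2+\delta}\le C_\delta\bigl(E(\Log z,p')+L^{-2+\delta}\bigr).
\end{equation}

\subsection{Embedding the model torus bundle}
The bundle $W\to\Sigma\setminus D$ of \cite{HZ2} is the part of $\{c_vz^v=1\}\subset\T$ over $U_v$, glued by projection to the part of $\T/w$ over $V_w$. In the coordinates $L^{-1}\log z=y+\sqrt{-1}\,\theta$ it carries the K\"ahler metric $g_W=G_{ik}(dy_idy_k+d\theta_id\theta_k)$. The $\theta_i$ have period $2\pi/L$. Derivatives will be taken in these coordinates.

Consider the $y=x$ mod $w$ with $(x,p)\in\Sigma$ and $\ell_w(p)<c$. Over such $x$ the monomials with $\la m,w\ra\le0$ are $O(e^{-cL})$, by admissibility. Put $z=z't^{-w}$ with $\Log z'=x$. The equation of $Z$ becomes
$$t=\sum_{\la m,w\ra=1}c_mz'^m+\sum_{\la m,w\ra\le0}c_mz'^m\,t^{1-\la m,w\ra}.$$
By Rouch\'e's theorem it has exactly one root with $|t|\le e^{c'L}$, for a small $c'>0$. This root is the first sum times $1+O(e^{-cL})$, and $t=0$ corresponds to a point of $D_w$. We obtain a holomorphic open embedding $j_w$ into $Z$ of the part of $\T/w$ over these $y$. It satisfies
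$$\Log j_w=x(y)+\sigma w,\qquad-C/L\le\sigma\le\infty,$$
and its image contains all points of $Z$ of this form with $\sigma\ge-c'$. Over $U_v$, taking $c_vz'^v=1$, we have $t=1+O(e^{-cLr_P})$.

Let $\Omega$ be the residue of $d\log z/(\sum c_mz^m-1)$. In the chart $j_w$ it is the invariant form times $1+O(e^{-cL})$. Let $\mu_0$ be the multiple of $|\Omega|^2$ whose leading term in these charts is $c_0\,dy$ times the Haar probability measure. Let $\mu=\omega^n/(n!(2\pi/L)^n)$. It is a constant multiple of $\mu_0$, of total mass $\Vol\partial Q$.

\begin{lemma}\label{lem:embed}
There is an embedding $j:W|_{\Sigma(\rho)}\to Z$ which locally differs from some $j_w$ by $O(e^{-c\e^{-\kappa}})$ with all derivatives. For $R\ge\rho$ let $Z(R)$ be the image of $W|_{\Sigma(R)}$. Then:
\begin{enumerate}
\item $\pi\circ j$ is at distance $\lesssim\e$ from the bundle projection, and $\pi^{-1}\Sigma(2R)\subset Z(R)$.
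\item The set $\{\dist(\Log z,P)>\rho\}$ has measure $O(\e^\infty)$. The preimage under $\pi$ or $\Log$ of a ball of radius $R\ge\e$ has measure $\lesssim R^n$.
\item $|\mu/\mu_0-1|\lesssim\e^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use $j_w$ over $V_w\cap\{r_Q>\rho/2\}$ and over $\{r_P>\rho/2,\ \ell_w<c\}$. Two different maps are used together only where $r_P>\rho/2$, and there they agree up to the stated error. Patch them by a partition of unity at the scale $\rho$. The first claim in (1) follows from \eqref{eq:pi} and \eqref{eq:cone}. So two points with the same image lie over one small ball, where $j_w^{-1}j$ is $C^1$-close to the identity. Hence $j$ is an embedding.

Let $\pi(z)\in\Sigma(2R)$. If $\Log z\in P$, it is at distance $\lesssim\e$ from $x^\circ$. Otherwise use \eqref{eq:cone}. If $r_Q\ge2R$, the sum there has one term. If $r_P\ge2R$, one monomial dominates the others, which forces $\sum\sigma_w=O(\e^\infty)$. In all cases $z$ lies in a chart $j_w$, over a point at distance $\lesssim\e$ from $\pi(z)$. This proves (1).

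Suppose that the largest monomial at $z\in Z$ has modulus $e^{Lt}$. Then $t\ge c\dist(\Log z,P)-C/L$ and $\Log z\in P+t_+\Delta^\vee$. It follows that the monomials larger than $e^{L(t-c)}$ belong to vertices of one simplex of $S$, and these are linearly independent. So the logarithmic gradient of the equation is at least $ce^{Lt}$. The flat area of $Z$ over a unit cube in $\log|z|$ is bounded in terms of the degree. Therefore
$$\mu_0\bigl(\Log^{-1}B(x,1/L)\bigr)\le CL^{-n}e^{-cL\dist(x,P)}.$$
Since $\Log Z$ lies within $C/L$ of a bounded number of hyperplanes, summation gives (2) for $\mu_0$.

By (1), (2) and Lemma~\ref{lem:geom}(2), both $Z\setminus Z(\rho)$ and $\Sigma\setminus\Sigma(\rho)$ have measure $\lesssim\rho^2$. Hence $|\mu_0(Z)-\Vol\partial Q|\lesssim\rho^2$. As $\kappa$ is arbitrary, (3) follows.
\end{proof}

\subsection{Estimates on the potentials}
Let $\HH_t=e^{t\Delta_g}$ be the heat semigroup of $Z$. We use the following consequences of $\operatorname{Ric}\ge0$: the Bishop-Gromov inequality; the bound $\Delta_g\frac12d(z,\cdot)^2\le2n$; the gradient, Poincar\'e and mean value inequalities; and the two-sided bounds of the form $C^{\pm1}\mu(B(z,\sqrt t))^{-1}\exp(-C^{\mp1}d^2/t)$ for the heat kernel \cite{LY}. They hold on compact orbifolds, where moreover a minimizing geodesic between smooth points stays in the smooth locus \cite{Bor,GKMS,JLZ}.

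\begin{prop}\label{prop:pot}
We have $\diam Z\le C$. After adding a constant to $\varphi$, we have $|\varphi-\psi|\le C_\delta L^{-2+\delta}$ on all of $Z$.
\end{prop}
\begin{proof}
Take $\e=1/L$.

{\it Step 1. A comparison potential.} Where $r_P(\Log z)\ge\rho/4$, the point $\Log z$ is within $O(\e^\infty)$ of a facet $P_v$. Let $\psi'(z)$ be the value of $\Phi$ at its orthogonal projection to $P_v$. Then $\psi'-\psi=O(\e^\infty)$, and $dd^c\psi'$ is the model form up to $O(\e^\infty)$. Over $V_w\cap\{r_Q\ge\rho/4\}$ the point $\pi(z)$ has $p\in Q_w$, so that
\begin{equation}\label{eq:cyl}
j_w^*(\psi-\la p_1,\Log\ra)=u_w(y).
\end{equation}
Let $\chi$ be a smooth function of $\Log z$ with $|\partial^k\chi|\le C_k\rho^{-k}$, equal to $-1$ for $r_P\le\rho/2$ and to $1$ for $r_P\ge3\rho/4$. Let $\tilde\psi$ be the regularized maximum, with parameter $\e^5/4$, of $\psi$ and $\psi'+\e^5\chi$. It is plurisubharmonic, equals $\psi$ where $r_P\le\rho/2$, and $|\tilde\psi-\psi|\le2\e^5$. On $Z(\rho)$ it is smooth, and $dd^c\tilde\psi$ differs from the model form by $\lesssim\e^3$.

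Let $\tilde\mu$ be its Monge-Amp\`ere measure, normalized like $\mu$. Then $|\tilde\mu/\mu-1|\lesssim\e^2$ on $Z(\rho)$.

The diameter bound follows as in \cite{LT}. Let $K=j(W|_{K_0})$. For cohomological reasons $\int_K\operatorname{tr}_{g_W}g\,d\mu\le C$. By the Poincar\'e inequality on $K$, each function $d(z,\cdot)$ is within $C$ of some constant $R_z$ on two thirds of $K$. By Bishop-Gromov the corresponding annulus has measure at most $C/R_z$. So $R_z\le C$ for all $z$, and $\diam Z\le C$.

{\it Step 2. The measure $\tilde\mu$ outside $Z(\rho)$.} Near a point with $\sigma_w>0$ in \eqref{eq:cone}, $\Phi-\la p_1,\cdot\ra$ is the function $\max_{p\in Q_w}\{\la p-p_1,\cdot\ra-\hat\Phi(p)\}$ on $N_\R/w$. The Monge-Amp\`ere measure of this function is $c_0\,dy$ on $V_w$ and zero elsewhere, because the gradient maps $V_w$ onto $\inte Q_w-p_1$. Thus $\tilde\mu\le C\mu$ on $\{\dist(\Log z,P)>\rho\}$, and this set has mass $O(\e^\infty)$ for both measures.

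Choose $\xi_i\in\Sigma\setminus\Sigma(2\rho)$ so that the $x_i$ form a maximal $\rho$-separated set. There are $\lesssim\rho^{2-n}$ of them. The sets $N_i=Z\cap\Log^{-1}B(x_i,C\rho)$ cover the rest of $Z\setminus Z(\rho)$. By \eqref{eq:pi}, $\tilde\psi-\la p_i,\Log\ra$ has oscillation $\lesssim\rho^2$ over the doubled ball. The Chern-Levine-Nirenberg inequality \cite{GZ}, with cutoffs depending on $\Log z$, bounds $\tilde\mu(N_i)$ by the normalized flat area of $Z$ over that ball. So $\tilde\mu(N_i)\lesssim\rho^n$.

{\it Step 3. A local bound.} Put $\vartheta=\varphi-\tilde\psi$, normalized to have median $0$ on $K$. Take any $\xi_1\in\Sigma$ and $w$ with $p_1\in Q_w$. Let $O$ be the image under $j_w$ of the part of $\T/w$ over $B(y_1,C\rho)$. We claim that for $q<\infty$ and a large $C'$,
\begin{equation}\label{eq:local}
\sup_O\vartheta+\Bigl(\rho^{-n}\!\int_O|\vartheta|^qd\mu\Bigr)^{1/q}\lesssim b(\xi_1)+\rho^2,\quad b(\xi_1):=\rho^{-n}\!\!\int_{Z(\rho)\cap\Log^{-1}B(x_1,C'\rho)}\!\!|\vartheta|\,d\mu ,
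\end{equation}
and that each of the two terms on the left obeys this bound.

In the chart $j_w$ the function $\varphi-\la p_1,\Log\ra+\hat\Phi(p_1)$ is smooth and plurisubharmonic. It differs from $\vartheta$ by $E(\Log,p_1)+O(\e^5)$. This is $\lesssim\rho^2$, by \eqref{eq:pi} and because $E(\cdot,p_1)$ does not increase along $w$. The maximum of our function over the torus is convex in $y$. A given ball $B(y_1,C''\rho)$ lies in the convex hull of $n+1$ points, at distance $O(\rho)$ from $y_1$, whose $\rho$-neighborhoods are in $\{r_P\ge2\rho\}$. The sub-mean value inequality at these points, on the universal cover, gives the upper bound over $B(y_1,C''\rho)$. For large $C''$ this ball also contains, well inside, a $\rho$-ball on which the mean of the absolute value is $\lesssim b(\xi_1)+\rho^2$. The $L^q$ bound follows from the compactness of normalized families of plurisubharmonic functions \cite{GZ}.

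The supremum of $\varphi-\psi$ over $Z$ equals its supremum over the sets $O$. Points with $\Log z\in P$ lie in such a set. If $\Log z\notin P$, let the $\sigma_w$ in \eqref{eq:cone} run over $[0,\infty]$ and vary the corresponding arguments. This maps a closed polydisc to $X_T$. On it $E(\Log,p)=0$, so $\varphi-\psi$ is plurisubharmonic on the hypersurface cut out by $Z$. Choose a maximum point with as many $\sigma_w=0$ as possible. By the maximum principle at most one $\sigma_w$ is non-zero, so this point lies in a set $O$.

{\it Step 4. Integration by parts.} Fix $q>4n$ and let $I=\int_{Z(\rho)}\bigl|d|\vartheta|^{q/2}\bigr|^2_{g_W}d\mu$. As in \cite{Yau}, we factor the difference of the two Monge-Amp\`ere measures and keep only the term with $(dd^c\tilde\psi)^{n-1}$. This gives
\begin{equation}\label{eq:ibp}
I\le C_q\int_Z|\vartheta|^{q-2}\vartheta\,(d\tilde\mu-d\mu).
\end{equation}
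By the normalization, $\int_K|\vartheta|^q\le CI$. Apply Lemma~\ref{lem:geom}(4) to the fiberwise $L^2$-norm of $|\vartheta|^{q/2}$, with $R=C$ and with $R\approx\rho$. The balls $B(x_i,C'\rho)$ have bounded overlap, so
$$\int_{Z(\rho)}|\vartheta|^qd\mu\lesssim I,\qquad\sum_i\rho^nb(\xi_i)^q\lesssim\rho^2I,\qquad\sum_i\rho^n\lesssim\rho^2 .$$
On $N_i$ the integrand of \eqref{eq:ibp} is at most $\vartheta_+^{q-1}d\tilde\mu+|\vartheta|^{q-1}d\mu$. Steps 1--3 and H\"older's inequality now give
$$I\lesssim\rho^2\bigl(I^{1/q}+\beta\bigr)^{q-1},\qquad\beta:=\rho^2+\e\|\vartheta\|_\infty .$$
Hence $I^{1/q}\lesssim\beta$. By Step 3, $\|\vartheta\|_{L^q(Z,\mu)}\lesssim\beta$ and $\sup\vartheta\lesssim\rho^{-n/q}\beta$.

Finally $\Delta_g\vartheta\le C$, so $-\vartheta\le\HH_{\e^2}|\vartheta|+C\e^2$. The kernel of $\HH_{\e^2}$ is at most $C\e^{-2n}$, by the diameter bound. Altogether $\|\vartheta\|_\infty\lesssim\e^{-2n/q}(\rho^2+\e\|\vartheta\|_\infty)$. The last term can be absorbed. Since $q$ and $\kappa$ are arbitrary, the proposition follows.
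\end{proof}

\subsection{Estimates on the metrics}
We use Savin's theorem \cite{Sav} in the form of \cite[Theorem 2.8]{Li2}. Let $u$ be a smooth solution of $(dd^cu)^n=1$ on the unit ball. Suppose that $(dd^c(u+u'))^n=1+f$, where $\|u'\|_{C^0}$ and $\|f\|_{C^{k-2,\alpha}}$ are small in terms of $\|u\|_{C^{k,\alpha}}$. Then $u'$ is small in $C^{k,\alpha}$ on the half ball.

\begin{prop}\label{prop:metric}
Over $\Sigma(\rho)$ we have $|\partial^k(j^*g-g_W)|\lesssim\e^2r^{-2-k}$. There is a function $\bar\vartheta$ on $\Sigma(\rho)$, with $|\partial^k\bar\vartheta|\lesssim\e^2r^{-k}$, such that $j^*g$ agrees with the semi-flat metric of $\bar G=G+\partial^2\bar\vartheta$ up to $O(\e^\infty)$ with all derivatives.
\end{prop}
\begin{proof}
Work on the universal cover of a chart $j_w$ used in Lemma~\ref{lem:embed}, and put $u'=j_w^*(\varphi-\la p_1,\Log\ra)-u_w$. By \eqref{eq:cyl}, or because $\sigma=O(\e^\infty)$, it equals $\varphi-\psi$ up to $O(\e^\infty)$. So $|u'|\lesssim\e^2$. The ratio of the two Monge-Amp\`ere measures is $(\mu/\mu_0)(1+O(e^{-cL}))$, with all derivatives.

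By Lemma~\ref{lem:geom}(1), a linear change of coordinates and a rescaling turn a neighborhood of radius $\approx r$ into the unit ball, with $u_w$ bounded in $C^k$. The rescaled $u'$ is $\lesssim\e^2/r^2\le\e^{2\kappa}$. So Savin's theorem applies, and $u'$ solves a uniformly elliptic linear equation with controlled coefficients. Schauder estimates give
\begin{equation}\label{eq:savin}
|\partial^ku'|\lesssim\e^2r^{-k}.
\end{equation}
A function of period $2\pi/L$ differs from its average by at most $(C/L)^k$ times a bound for its $k$-th derivatives. Since $Lr\ge\e^{-\kappa}$, the function $u'$ equals its torus average up to $O(\e^\infty)$, with all derivatives. The averages agree on overlaps to the same order, and we patch them to get $\bar\vartheta$.
\end{proof}

\section{Distances on the hypersurfaces}
The metric $g$ has been estimated only on $Z(\rho)$, where the error $\e^2/r^2$ may be much larger than $\e$, and a geodesic may follow the discriminant for a long time. So Proposition~\ref{prop:metric} alone does not give the rate. We will replace a geodesic by a few arcs in $Z(\rho)$ along which $\bar G$ has small total variation. The length of such an arc is sensitive only to the {\it first} derivatives of the potential.

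\subsection{A rough comparison}
\begin{lemma}\label{lem:rough}
For all $z,z'\in Z$,
$$|\pi(z)-\pi(z')|^{1+\delta}\le C_\delta(d(z,z')+1/L),\qquad d(z,z')\lesssim|\pi(z)-\pi(z')|+\rho .$$
We have $d(z,Z(4\rho))\lesssim\rho$. For $\rho\le R\le C$,
$$\mu(B(z,R))\approx R^n,\qquad\mu(B(z,R)\setminus Z(4\rho))\lesssim\rho^2R^{n-2}.$$
\end{lemma}
\begin{proof}
For $p\in\partial Q$ let $f_p=\varphi-\la p,\Log\ra+\hat\Phi(p)+\|\varphi-\psi\|_\infty$. Then $f_p\ge E(\Log,p)\ge0$, and
$$dd^cf_p=\omega-\tfrac{2\pi}L\sum\ell_w(p)[D_w]\le\omega .$$
So $\HH_tf_p\le f_p+Ct$. Let $z,z'\in\T$, let $p,p'$ be the second components of $\pi(z),\pi(z')$, and put $t=d(z,z')^2$. The kernel bounds and Proposition~\ref{prop:pot} give
$$\HH_t(f_p+f_{p'})(z)\le\HH_tf_p(z)+C\HH_{Ct}f_{p'}(z')\le C_\delta(t+L^{-2+\delta}).$$
So $f_p+f_{p'}$ obeys this bound at some point. Applying \eqref{eq:coerc} there proves the first inequality. The two upper bounds for measures follow from it, by Lemmas~\ref{lem:geom}(2) and \ref{lem:embed}.

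For points of $Z(\rho)$ the second inequality follows by lifting the paths of Lemma~\ref{lem:geom}(3), since the fibers have diameter $\lesssim\e$. Hence balls centered in $Z(\rho)$ have measure $\gtrsim R^n$, first for $R\ge\e^{-\delta}\rho$ and then for $R\ge\rho$ by Bishop-Gromov. Suppose that $R=d(z,Z(4\rho))\ge\rho$. Then
$$R^n\lesssim\mu(B(z,2R))\le C\mu(B(z,R))\lesssim\rho^2R^{n-2},$$
so $R\lesssim\rho$. The remaining claims follow.
\end{proof}

\subsection{Geodesics near the discriminant}
Let $\kappa$ be small, and put $\Lambda=\e^{-\kappa}$ and $\tau=(\Lambda\rho)^2$. In $\Lambda^C$ the exponent depends only on $n$. Fix a smooth point $z_*\in Z$ and set
$$F=\tfrac12d(z_*,\cdot)^2,\qquad F_\sigma=\HH_\sigma F,\qquad\Theta_\sigma=F-F_\sigma+2n\sigma .$$
By Laplacian comparison $\Theta_\sigma$ is non-negative and non-decreasing in $\sigma$.

\begin{lemma}\label{lem:arc}
Let $z\in Z(4\rho)$ satisfy $\Theta_{2\tau}(z)\le112n\tau$, and let $z(t)$ be a minimizing geodesic with $z(0)=z_*$ and $z(1)=z$. Then, with $\alpha=\Lambda^{-C}$, the arc $z([1-\alpha,1])$ lies in $Z(2\rho)$. Along its projection to $\Sigma$ we have $\int|d\bar G/dt|\,dt\le\Lambda^C$.
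\end{lemma}
\begin{proof}
Since $|\nabla F|^2=2F$ and $\operatorname{Ric}=0$, Bochner's formula gives
$$2F_\sigma=|\nabla F_\sigma|^2+2\int_0^\sigma\HH_{\sigma-\sigma'}|\nabla^2F_{\sigma'}|^2d\sigma'.$$
Using $F(z(t))=t^2|\dot z|^2/2$ we deduce
$$t^2\frac d{dt}\,\frac{(F-F_\sigma)(z(t))}t=\tfrac12|t\dot z-\nabla F_\sigma|^2+\int_0^\sigma\HH_{\sigma-\sigma'}|\nabla^2F_{\sigma'}|^2d\sigma' .$$
So for $\sigma=\tau$ and $\sigma=2\tau$ the right side has integral at most $C\tau$ over $t\in[\frac12,1]$.

The tensor $\nabla^2F_\sigma$ solves the Lichnerowicz heat equation. Near $Z(\rho)$ the universal covers of the charts have bounded geometry at a scale $\approx\rho$. So $|\nabla^2F_\tau|^2$ is controlled there by its mean over a parabolic cylinder of that size. Combine this with the lower bound for the heat kernel and Lemma~\ref{lem:rough}. We find that
$$\mathcal K(t):=1+\tau^{-1/2}|t\dot z-\nabla F_\tau|+\sup_{B(z(t),\sqrt\tau)\cap Z(\rho)}|\nabla^2F_\tau|\qquad\text{satisfies}\qquad\int_{1/2}^1\mathcal K^2dt\le\Lambda^C .$$

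On $Z(\rho)$, parabolic estimates give $|\partial^kF_\tau|\lesssim\rho^{1-k}$ for $k\ge1$. So $F_\tau$ agrees with its torus average $\bar F$ up to $O(\e^\infty)$, with all derivatives. Let $\Xi=\bar G^{-1}d\bar F$. For the semi-flat metric the Hessian of $\bar F$ has the vertical block $\frac12\partial_\Xi\bar G$ and the horizontal block $\partial^2\bar F-\frac12\partial_\Xi\bar G$. Also $\bar G\,\partial\Xi=\partial^2\bar F-\partial_\Xi\bar G$, because $\partial\bar G$ is totally symmetric. Thus, on the projection of $B(z(t),\sqrt\tau)\cap Z(\rho)$,
\begin{equation}\label{eq:parallel}
|\partial_\Xi\bar G|+|\partial\Xi|+|\partial^2\bar F|\lesssim\mathcal K(t).
\end{equation}

Now we use the monodromy. Suppose that $z(t)$ lies over a point $\xi$ with $2\rho\le r\le4\rho$. Let $v\ne v'$ and $w\ne w'$ be indices whose functions $\ell$ are at most $5\rho$ at $\xi$. By \eqref{eq:pieces}, in mixed coordinates there is a rectangle within $C\rho$ of $\xi$ whose sides lie in $\Sigma(\rho)$, and successively in $U_v$, $V_w$, $U_{v'}$, $V_{w'}$. We compute up to errors $\lesssim\rho\mathcal K$. By \eqref{eq:parallel}, $\Xi$ is a constant $\Xi_v\in v^\perp$ on the first side and a constant $\Xi_{v'}\in v'^\perp$ on the third. The other two sides show that $\Xi_v-\Xi_{v'}$ is a multiple of $w$ and of $w'$. So it vanishes, and $\la v-v',\Xi\ra=0$. The function $\la v-v',\Xi\ra$ is well defined in all charts near $\xi$, and Lemma~\ref{lem:geom}(3) carries the estimate to $\xi$. Together with the dual argument,
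\begin{equation}\label{eq:tangent}
|\la v-v',\Xi\ra|+|\la d\bar F,w-w'\ra|\lesssim\rho\,\mathcal K(t)\quad\text{at }\xi .
\end{equation}

Near $\xi$ the function $r$ is piecewise linear in the $\la v-v',x\ra$ and $\la p,w-w'\ra$. Let $\bar r$ be obtained by replacing $p$ with $p+d\bar\vartheta$. Then $|\bar r-r|\lesssim\e^2/\rho$. The derivative of $p+d\bar\vartheta$ along $\Xi$ is $d\bar F$. The velocity of the projected geodesic differs from $\Xi/t$ by $\lesssim\sqrt\tau\mathcal K$. So \eqref{eq:tangent} gives $|d\bar r/dt|\lesssim\sqrt\tau\mathcal K$ whenever $2\rho\le r\le4\rho$. In a time $\alpha$ this accounts for a change of at most $\rho\sqrt\alpha\Lambda^C$, which is less than $\rho$ for suitable $\alpha=\Lambda^{-C}$. Hence the arc stays in $Z(2\rho)$.

Finally $|d\bar G/dt|\lesssim\mathcal K+\sqrt\tau\mathcal K/\rho$, by \eqref{eq:parallel} and Lemma~\ref{lem:geom}(1).
\end{proof}

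Call a Hessian metric $G'\approx1$ on $\Sigma(\rho)$ a {\it neighbor} of $\bar G$ if, in each ball of a small fixed radius, it has the form $\bar G+\partial^2\vartheta'$ with $|d\vartheta'|\lesssim\e$.

\begin{lemma}\label{lem:transfer}
Let $G'$ be a neighbor of $\bar G$, and let $y(t)$ be a curve in $\Sigma(2\rho)$ inside one such ball. Then it can be moved by $\lesssim\e$ to a curve whose $G'$-length exceeds the $\bar G$-length of $y(t)$ by $\lesssim\e\int|d\bar G/dt|\,dt$.
\end{lemma}
\begin{proof}
Let $\bar u$ be a local potential of $\bar G$, and $u'=\bar u+\vartheta'$. Define a vector $a(t)$ by
$$\nabla u'(y+a)+\bar G(y)\,a=\nabla\bar u(y).$$
The left side is the gradient of a uniformly convex function of $a$. So there is a unique solution with $|a|\lesssim\e$, and it does not depend on the affine chart. Put $b=\frac12\bar G^{-1}(d\bar G/dt)\,a$. The square of the $G'$-speed of $y+a$ is
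$$\Bigl\langle\frac d{dt}\nabla u'(y+a),\ \dot y+\dot a\Bigr\rangle=\la\bar G(\dot y-\dot a-2b),\dot y+\dot a\ra=|\dot y-b|^2_{\bar G}-|\dot a+b|^2_{\bar G}.$$
So the speed is at most $|\dot y|_{\bar G}+|b|_{\bar G}$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $G'$ be a neighbor of $\bar G$, and let $z_*,z^*\in Z(4\rho)$. Their projections are joined in $\Sigma(\rho)$ by a path of $G'$-length at most $d(z_*,z^*)+\Lambda^C\e$.
\end{lemma}
\begin{proof}
Let $F^*=\frac12d(z^*,\cdot)^2$. For $0<t\le\frac12$ put
$$\EE(z,t)=F(z)+\frac t{1-t}F^*(z)-\frac t2\,d(z_*,z^*)^2 .$$
The triangle inequality and $(a+b)^2/(t_1+t_2)\le a^2/t_1+b^2/t_2$ show two things. First, $\EE\ge0$. Second, $\EE(z(t'),t't)\le t'\EE(z,t)$ along a minimizing geodesic from $z(0)=z_*$ to $z(1)=z$.

Consider the averaging operator $\RR=\tau^{-1}\int_0^\infty e^{-\sigma/\tau}\HH_\sigma\,d\sigma$. It increases half the square of a distance function by at most $2n\tau$. From $\HH_\sigma\Theta_{2\tau}=\Theta_{\sigma+2\tau}-\Theta_\sigma\le\Theta_{\sigma+2\tau}$ we get
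$$\RR\Theta_{2\tau}\le8(F-\RR F+2n\tau).$$
Let $\mathbf 1$ be the indicator function of $Z\setminus Z(4\rho)$. Since $\rho^2/\tau=\Lambda^{-2}$, Lemma~\ref{lem:rough} and the kernel bounds give $\RR\mathbf 1\le1/14$ for small $\e$. Averaging with $\RR$, we see that for every $(z,t)$ there is a smooth point $z'$ with
\begin{equation}\label{eq:jump}
\EE(z',t)+\tfrac18\Theta_{2\tau}(z')+14n\tau\mathbf 1(z')+\tfrac12d(z,z')^2\le\EE(z,t)+7n\tau .
\end{equation}

Start with $t=\frac12$ at a midpoint of $z_*$ and $z^*$, where $\EE=0$. At each step jump from $z$ to $z'$. If $z'$ satisfies the hypotheses of Lemma~\ref{lem:arc}, call the step good, move on to $z'(1-\alpha)$, and replace $t$ by $(1-\alpha)t$. Otherwise stay at $z'$. Stop when $t\le\e^2$, which takes at most $\Lambda^C$ good steps.

By \eqref{eq:jump} a good step raises $\EE$ by at most $7n\tau$, and any other step lowers it by at least $7n\tau$. So at any time at least half of the steps have been good. Hence the process stops after at most $\Lambda^C$ steps, and $\EE\le\Lambda^C\e^2$ throughout. It follows that the jumps have total length at most $\Lambda^C\e$, and that we end within $\Lambda^C\e$ of $z_*$. Each arc lowers $d(z_*,\cdot)$ by its length. So the arcs have total length at most $\frac12d(z_*,z^*)+\Lambda^C\e$.

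Do the same from the midpoint toward $z^*$. Project all the arcs to $\Sigma$ and apply Lemma~\ref{lem:transfer} to each of them. Close the gaps by Lemmas~\ref{lem:rough} and \ref{lem:geom}(3).
\end{proof}

\subsection{Comparison of the distance functions}
\begin{prop}\label{prop:dist}
For all $z,z'\in Z$,
$$|d(z,z')-d_\Sigma(\pi(z),\pi(z'))|\le C_\delta L^{-1+\delta},$$
and $\pi(Z)$ is $C_\delta L^{-1+\delta}$-dense. Moreover $d_\Sigma(\xi,\xi')\ge c_\delta|\xi-\xi'|^{1+\delta}$. So the sphere $\Sigma$ is the metric completion of $\Sigma\setminus D$.
\end{prop}
\begin{proof}
Let $\e=1/L$. Up to errors $\Lambda^C\e$ we may assume that $z,z'\in Z(4\rho)$, over $\xi,\xi'$. The metric $G$ is a neighbor of $\bar G$. So Lemma~\ref{lem:chain} gives $d_\Sigma(\xi,\xi')\le d(z,z')+\Lambda^C\e$.

For the converse take a second hypersurface $Z_1$, with the same $(\lambda,\nu)$ and with $L_1\ge L$. All the above applies to $Z_1$ with the same $\e$ and $\rho$, and $\bar G$ is a neighbor of $\bar G_1$. Let $z_1,z_1'\in Z_1$ lie over $\xi,\xi'$. Apply Lemma~\ref{lem:chain} on $Z_1$ and lift the resulting path horizontally to $Z$. This gives
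$$d(z,z')\le d_1(z_1,z_1')+\Lambda^C\e .$$
Let $L_1\to\infty$. By Proposition~\ref{prop:metric} and Lemma~\ref{lem:rough}, now with $1/L_1$ in place of $\e$, any fixed path in $\Sigma\setminus D$ lifts to $Z_1$ with asymptotically the same length. So $\limsup d_1(z_1,z_1')\le d_\Sigma(\xi,\xi')$. Since $\kappa$ is arbitrary, the first claim follows.

Density follows from Lemmas~\ref{lem:geom}(3) and \ref{lem:embed}(1). The lower bound for $d_\Sigma$ is the limit of the first inequality of Lemma~\ref{lem:rough} as $L\to\infty$.
\end{proof}

\begin{prop}\label{prop:param}
The Gromov-Hausdorff distance between the pairs $(\Sigma,D)$ of $(\lambda,\nu)$ and $(\lambda',\nu')$ is at most $C_\delta(|\lambda-\lambda'|+|\nu-\nu'|)^{1-\delta}$.
\end{prop}
\begin{proof}
The pair $(\Sigma,D)$ does not change when the roles of $P$ and $Q$ are exchanged. So we may assume $\lambda=\lambda'$. Let $\e=|\nu-\nu'|$, and fix a hypersurface $Z$ with $L=1/\e$. Let $\nu_t$, $0\le t\le\e$, be the segment from $\nu$ to $\nu'$, with Ricci-flat potentials $\varphi_t$ smooth in $t$.

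Fix $t$, and cover $Z$ by a bounded number of balls $B(z_i,c/4)$. By Lemma~\ref{lem:rough}, for small $c$ the facets $Q_w$ which come close to $\pi(B(z_i,c))$ have independent normals. Choose a bounded $e_i\in M_\R$ with $\la e_i,w\ra=\dot\nu_w$ for these $w$. Then $f_i=\dot\varphi_t-\la e_i,\Log\ra$ is smooth on $B(z_i,c)$. Its Laplacian is a bounded constant, because the volume form varies by a constant factor. The differences $f_i-f_k$ are harmonic, and bounded by \eqref{eq:cone}. So their gradients are bounded on the overlaps of the half balls.

Let $f=\sum\chi_if_i$, for a uniformly Lipschitz partition of unity supported in the half balls. Normalize $\dot\varphi_t$ so that $f$ has mean zero. On the $i$-th half ball $\nabla f-\nabla f_i$ is bounded. Hence
$$\int|\nabla f|^2=\sum_i\int\la\nabla(\chi_if),\nabla f\ra\le C(\|f\|_2+\|\nabla f\|_2),$$
and $\|\nabla f\|_2\le C$ by the Poincar\'e inequality. By Bochner's formula $|\nabla f_i|^2$ is subharmonic. So $|\nabla f_i|\le C$ on $B(z_i,c/4)$.

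Identify all the spheres with $\partial P$, and let $x\in\Sigma(\rho)$ at $t=0$. Choose $e$ as above for the facets close to this point; on a ball over $x$ it changes $f_i$ by a function with bounded gradient. As long as $r\ge\rho/2$ at $x$, we integrate the gradient bound in $t$ and use \eqref{eq:savin}. This gives
$$|d(\Phi_t-\Phi_0-t\la e,\cdot\ra)|\lesssim\e$$
in the affine chart at $x$. So $p$ and $r$ move by $\lesssim\e$. By continuity $r\ge\rho/2$ for all $t\le\e$, with the same chart.

Thus the metric of $\Sigma'$ is a neighbor of $\bar G$. By Lemma~\ref{lem:chain}, Proposition~\ref{prop:dist} and \eqref{eq:holder}, $d_{\Sigma'}\le d_\Sigma+\Lambda^C\e$ on $\partial P$. Also $D'$ misses $\Sigma(\rho)$, so it is at distance $\lesssim\rho$ from $D$. It remains to exchange $\nu$ and $\nu'$, and to take $\kappa$ small.
\end{proof}

\subsection{The rate of collapse in one-parameter families}
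Let $Z_s\subset X_T$ be defined by
$$\sum_{m\in\Delta\cap M,\ m\ne0}a_ms^{-\lambda_0(m)}z^m=1 .$$
Here $a_v\ne0$, and at the lattice points which are not vertices of $S$ the exponent $\lambda_0(m)$ exceeds the value of the piecewise linear function. Put $L=\log|s|$. Let $W_s$ be the model bundle for $\lambda_v=\lambda_0(v)-L^{-1}\log|a_v|$ and $\nu=\nu_0$, as in \cite{HZ2}. Let $(\Sigma,D)$ now be the pair of $(\lambda_0,\nu_0)$.

\begin{thm}\label{thm:main}
Let $(\lambda_0,\nu_0)$ be admissible, and give $Z_s$ the Ricci-flat metric in the class $2\pi[\nu_0]/L$. Let $\delta>0$ and $0<\kappa<1$. Then for large $|s|$:
\begin{enumerate}
\item $cL^{-1}\le d_{GH}(Z_s,\Sigma)\le CL^{-1+\delta}$.
\item There is a diffeomorphism of a region $Z_s^{\rm sm}\subset Z_s$ onto the part of $W_s$ over $\{r\ge L^{-1+\kappa}\}$. It identifies the complex structures up to $O(e^{-cL^\kappa})$, and the scalar products up to a relative error $CL^\delta(Lr)^{-2}$.
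\item The pair $(Z_s,Z_s\setminus Z_s^{\rm sm})$ is within $CL^{-1+\kappa+\delta}$ of $(\Sigma,D)$. The set $Z_s\setminus Z_s^{\rm sm}$ carries at most the fraction $CL^{-2+2\kappa+\delta}$ of the volume.
\item If $n=2$, then $d_{GH}(Z_s,\Sigma)\ge cL^{-1}\sqrt{\log L}$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $\e=1/L$ and $Z_s^{\rm sm}=Z(\rho)$. Since $|\lambda-\lambda_0|\le C/L$, the upper bound in (1) follows from Propositions~\ref{prop:dist} and \ref{prop:param}. With Lemmas~\ref{lem:geom}(2) and \ref{lem:embed} they also give (3). Statement (2) is Lemma~\ref{lem:embed} and Proposition~\ref{prop:metric}.

For the lower bound in (1), fix a ball in $\Sigma$ whose double is disjoint from $D$. Under a nearly optimal correspondence, some point of this ball corresponds to a point $z\in Z(c')$, for a fixed small $c'$. This is because $Z(c')$ is $o(1)$-dense as $c'\to0$ and $L\to\infty$. Near $z$ the space $Z_s$ is uniformly bi-Lipschitz to the product of $\R^n$ and a torus with sides $1/L$. So for each integer $k$ the ball $B(z,1/L)$ contains $ck^{2n}$ points at mutual distances at least $1/(kL)$. The corresponding ball of radius $2/L$ in $\Sigma$ contains at most $Ck^n$ points at mutual distances at least $1/(2kL)$. For a large fixed $k$ this forces $d_{GH}\ge c/(kL)$.

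Let $n=2$. The set $D$ is finite, and it is non-empty because $S^2$ has no affine structure. At a point of $D$ there are exactly two facets $v,v'$ and two facets $w,w'$. Choose affine coordinates with $y_1=\ell_v-\ell_{v'}$ and $\partial/\partial y_2=w'-w$. Then $(y_1,\eta_2)$ are mixed coordinates, which we center at this point. With the constant $c_1=\det G$,
$$g_\Sigma=V\,(c_1dy_1^2+d\eta_2^2),\qquad V=1/G_{22}=\partial y_2/\partial\eta_2 .$$
Affine functions are harmonic, since $\det G$ is constant. So $V$ is a positive harmonic function of $\mathsf z=\eta_2+\sqrt{-c_1}\,y_1$ on a punctured disc of fixed size. It is the real part of $2\partial y_2/\partial\mathsf z$, and the monodromy adds $\pm y_1$ to $y_2$. By B\^ocher's theorem $V$ is $(2\pi\sqrt{c_1})^{-1}\log(1/|\mathsf z|)$ plus a function harmonic on the whole disc.

This has two consequences. First, every ball of radius $R\le c$ in $\Sigma$ has area comparable to $R^2$. So it contains at most $Ck^2$ points at mutual distances at least $R/(4k)$.

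Second, by the minimum principle $V\ge c\log L$ on the base of $W_s$ at $|\mathsf z|=L^{-1/2}$. There $|dy_1|^2=1/(c_1V)$, and $dy_1$ is integral. So the torus fiber has diameter at least $R=cL^{-1}\sqrt{\log L}$. By (2) and Lemma~\ref{lem:geom}(1), an $R$-ball of $Z_s$ at this place is nearly isometric to a ball in the product of $\R^2$ and this torus. So it contains $ck^3$ points at mutual distances at least $R/k$. Comparing the two counts for a large fixed $k$ proves (4).
\end{proof}

\begin{remark}
Parts (2) and (3) give Conjecture~2 of \cite{KS} for admissible data, with explicit error terms. The estimates are uniform in the phases of the coefficients and in $(\lambda,\nu)$ near $(\lambda_0,\nu_0)$. So they apply equally to irrational K\"ahler classes and to degenerations with several parameters.
\end{remark}

\end{document}
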